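\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\cd}{\operatorname{codeg}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\tK}{\widetilde K}
\newcommand{\eps}{\varepsilon}

\title{Zarankiewicz numbers can be polynomially larger\\ than Tur\'an numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s and Simonovits conjectured that the Zarankiewicz number and the Tur\'an number of a bipartite graph have the same order of magnitude. Dong, Gao and Liu proved that this conjecture is equivalent to two conjectures on gluing graphs at a vertex. We disprove all three. For every $\eps>0$ we construct a connected bipartite graph $H$ of maximum degree $8$ with $\ex(n,H)=O(n^{9/7+\eps})$ and $z(n,n,H)=\Omega(n^{4/3})$. Gluing two copies of $H$ at vertices from opposite classes raises the Tur\'an number to $\Omega(n^{4/3})$. The same method shows that the compactness conjecture fails for a family of just two connected bipartite graphs containing cycles.
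\end{abstract}

\section{Introduction}

The Tur\'an number $\ex(n,H)$ is the largest number of edges in an $n$-vertex graph with no subgraph isomorphic to $H$. For bipartite $H$, let $\ex(n,n,H)$ be the same maximum over subgraphs of $K_{n,n}$. The Zarankiewicz number $z(n,n,H)$ is the largest number of edges in a subgraph of $K_{n,n}$ with no copy of $H$ in one prescribed orientation, that is, with a prescribed class of $H$ on the left. Write $H_1^u\odot H_2^v$ for the graph obtained from disjoint copies of $H_1$ and $H_2$ by identifying $u\in V(H_1)$ with $v\in V(H_2)$.

We consider three conjectures about bipartite graphs. The first is due to Erd\H{o}s and Simonovits \cite{Sim} (see \cite[Conjecture 2.12]{FS}), and the other two to Dong, Gao and Liu \cite{DGL}.
\begin{itemize}
\item[(A)] $z(n,n,H)=\Theta(\ex(n,n,H))$ for every $H$.
\item[(B)] $\ex(n,H_1^u\odot H_2^v)=\Theta(\ex(n,H_1)+\ex(n,H_2))$ for all $H_1,H_2,u,v$.
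\item[(C)] $\ex(n,H^u\odot H^v)=\Theta(\ex(n,H))$ for all $H,u,v$.
\end{itemize}

\paragraph{Previous results.}
The main theorem of \cite{DGL} says that (A), (B) and (C) are equivalent. That paper also proves (C) when $H$ is connected and $u,v$ lie in the same class. Jin, Longbrake and Yepremyan \cite{JLY} proved related positive results on gluing along an edge. To our knowledge, the three conjectures have remained open.

The related compactness conjecture of Erd\H{o}s and Simonovits asserts that every finite family $\mathcal F$ of graphs containing cycles has a member $F$ with $\ex(n,F)=O(\ex(n,\mathcal F))$. It was disproved in 2026 by OpenAI \cite{OAI}, with a finite family of connected bipartite graphs satisfying $\ex(n,\mathcal F)=O(n^{4/3-1/48})$ and $\ex(n,F)=\Omega(n^{4/3})$ for all $F\in\mathcal F$. A counterexample to (A) is more constrained: the forbidden objects must be the two orientations of a single graph.

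\paragraph{The construction.}
Write $\tK$ for the graph obtained by subdividing every edge of a graph $K$ once. The original vertices are its \emph{branch vertices}, and the new ones are its \emph{subdivision vertices}.

Let $\ell\ge3$ be odd. Take disjoint sets $P_0=\{u\},P_1,\dots,P_{\ell-1},P_\ell=\{v\}$ with $|P_i|=2$ for $0<i<\ell$. Join consecutive sets completely, and subdivide every edge once. We call the result an \emph{$\ell$-chain} from $u$ to $v$. It has $6(\ell-1)$ \emph{internal} vertices, meaning vertices other than $u,v$.

Given a bipartite graph $F$ with ordered bipartition $(A,B)$, define $F^{[\ell]}$ as follows.
\begin{enumerate}
\item Start with the vertex set $A\cup B$ and no edges.
\item For each $x\in A$, add two new vertices $a_x,a'_x$, both adjacent to $x$.
\item For each edge $xb$ of $F$, where $x\in A$, add an $\ell$-chain from $a_x$ to $b$ and an $\ell$-chain from $a'_x$ to $b$. Every chain has its own new internal vertices.
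\end{enumerate}
Thus $F^{[\ell]}$ is itself obtained by subdividing each edge of a simple graph once. Its branch vertices are the vertices of $B$, the vertices $a_x,a'_x$, and the branch vertices of the chains. Put
\[
H_\ell=(\tK_{3,3})^{[\ell]},\qquad J_\ell=(C_4)^{[\ell]},
\]
where for $\tK_{3,3}$ the set $A$ consists of the six branch vertices and $B$ of the nine subdivision vertices. Both graphs are connected and bipartite, with maximum degree $8$ and fewer than $216\ell$ vertices.

\paragraph{New results.}
Note that $9/7=4/3-1/21$.

\begin{theorem}\label{main}
Let $\eps>0$, let $\ell\equiv3\pmod4$ be sufficiently large, and put $H=H_\ell$. Then
\[
\ex(n,H)=O(n^{9/7+\eps})\qquad\text{and}\qquad z(n,n,H)=\Omega(n^{4/3}).
\]
Moreover, $\ex(n,H^u\odot H^v)=\Omega(n^{4/3})$ whenever $u,v$ lie in different classes of $H$.
\end{theorem}

Since $\ex(n,n,H)\le\ex(2n,H)$, each of (A), (B) and (C) fails, by a factor of $\Omega(n^{1/21-\eps})$. In particular, the same-class hypothesis in the gluing theorem of \cite{DGL} cannot be removed.

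Let $K^*$ be obtained from two copies of $\tK_{3,3}$ by identifying a branch vertex of one with a subdivision vertex of the other. Our second theorem gives a counterexample to compactness with the least possible number of graphs, and with a larger gap than that of \cite{OAI}.

\begin{theorem}\label{two}
Let $\eps>0$ and let $\ell\equiv3\pmod4$ be sufficiently large. Then $\ex(n,J_\ell)$ and $\ex(n,K^*)$ are both $\Omega(n^{4/3})$, but $\ex(n,\{J_\ell,K^*\})=O(n^{9/7+\eps})$.
\end{theorem}

\paragraph{Outline and credit.}
In a symplectic generalized quadrangle, the two chains that replace an edge force that edge to be present. For odd order, this excludes one orientation of $H_\ell$. For the upper bound, we show that almost every edge of a dense, almost regular $H_\ell$-free graph can be replaced by such chains. We also show that the absence of one orientation of $H_\ell$ forces a copy of $\tK_{3,3}$ on these edges. Replacing its edges gives $H_\ell$ in the other orientation.

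The use of symplectic quadrangles of odd and even order, and the idea of forcing $\tK_{3,3}$ by forbidding a second configuration, come from \cite{OAI}. We also use heavy and light pairs as in \cite{CL,Jan1}, an auxiliary graph on pairs as in \cite{Jan2}, a weighted form of Tomon's $\alpha$-maximal graphs \cite{Tom}, and dependent random choice \cite{FoS}. Apart from textbook facts, the only results used without proof are a standard regularization lemma and, for Theorem~\ref{two} only, the self-duality of symplectic quadrangles of even order.

\section{The lower bounds}

Equip $V=\mathbb F_q^4$ with a nondegenerate alternating form $\langle\cdot,\cdot\rangle$. A \emph{point} is a one-dimensional subspace. A \emph{line} is a two-dimensional subspace $L$ with $L=L^\perp$. Let $W(q)$ be the incidence graph of points and lines. It is $(q+1)$-regular and $C_4$-free, and each class has $q^3+q^2+q+1$ vertices. Two points with a common neighbour are orthogonal.

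\begin{lemma}\label{force}
If $W(q)$ contains $F^{[\ell]}$ with its branch vertices at points, then it contains $F$ with $A$ at lines and $B$ at points.
\end{lemma}

\begin{proof}
Consider one of the chains, with layers $P_0=\{u\},P_1,\dots,P_\ell=\{v\}$. For $0<i<\ell$, the two distinct points of $P_i$ span a two-dimensional space $U_i$. Consecutive layers are orthogonal, so $U_{i+1}=U_i^\perp$ for $1\le i\le\ell-2$. Since $\ell$ is odd, $U_{\ell-1}=U_1^\perp$. Now $u\subseteq U_1^\perp$ and $v\subseteq U_{\ell-1}^\perp=U_1$. Hence the ends of every chain are orthogonal.

Let $xb$ be an edge of $F$. The line $x$ is spanned by the distinct points $a_x,a'_x$, and $b$ is orthogonal to both. Therefore $b\subseteq x^\perp=x$, so $xb$ is an edge of $W(q)$.
\end{proof}

The next fact is classical (see \cite[Chapter 3]{PT}). We include a proof.

\begin{lemma}\label{grid}
For odd $q$, the graph $W(q)$ has no $\tK_{3,3}$ with its branch vertices at lines.
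\end{lemma}

\begin{proof}
Such a copy consists of six distinct lines $R_1,R_2,R_3,L_1,L_2,L_3$ and nine distinct points $p_{ij}\subseteq R_i\cap L_j$. Suppose that $R_1,R_2$ share a point $p$, and choose $j$ with $p\ne p_{1j},p_{2j}$. The points $p,p_{1j},p_{2j}$ are pairwise orthogonal and span the three-dimensional space $R_1+R_2$, contradicting nondegeneracy. By symmetry, any two of the $R_i$ intersect trivially.

Thus $V=R_1\oplus R_2$ and $R_3=\{e+\phi e:e\in R_1\}$ for an isomorphism $\phi:R_1\to R_2$. The form $g(e,f)=\langle e,\phi f\rangle$ on $R_1$ is symmetric, because
\[
0=\langle e+\phi e,f+\phi f\rangle=g(e,f)-g(f,e).
\]
Let $e_j+\phi e_j$ span $p_{3j}$. Since $L_j=p_{1j}+p_{2j}$, the vectors $e_j$ and $\phi e_j$ span $p_{1j}$ and $p_{2j}$, respectively. Hence $g(e_j,e_j)=0$. The binary quadratic form $g(e,e)$ has three distinct projective zeros, so it vanishes identically. As $q$ is odd, $g=0$. Then $R_2\subseteq R_1^\perp=R_1$, a contradiction.
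\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{main} and \ref{two}]
Let $q$ be odd. By Lemmas \ref{force} and \ref{grid}, $W(q)$ has no $H_\ell$ with its branch vertices at points. If $u,v$ lie in different classes, a copy of $H_\ell^u\odot H_\ell^v$ in a bipartite graph contains $H_\ell$ in both orientations. So $W(q)$ has no such copy. Likewise, Lemma \ref{grid} shows that $W(q)$ is $K^*$-free.

Let $q$ be even. Since $W(q)$ is $C_4$-free, Lemma \ref{force} shows that it has no $J_\ell$ with its branch vertices at points. For even $q$, the graph $W(q)$ has an automorphism exchanging points and lines \cite[3.2.1]{PT}. Hence it is $J_\ell$-free.

In each case take the largest power $q$ of $3$, respectively of $2$, for which $W(q)$ fits on the available vertices, and add isolated vertices. The resulting graph has $\Omega(n^{4/3})$ edges.
\end{proof}

\section{Setting for the upper bounds}\label{setting}

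We may assume $\eps<1/21$. Put
\[
\alpha=\min\{\eps,1/200\},\qquad \ell=4k+3,\qquad h=216\ell,\qquad t=2h,\qquad \sigma=\alpha/t.
\]
Since $t$ is linear in $k$, every sufficiently large $k$ satisfies
\begin{equation}\label{kchoice}
\sigma(1+\alpha)^k>4.
\end{equation}
Fix such a $k$. Both $H_\ell$ and $J_\ell$ have fewer than $h$ vertices and are subgraphs of $\tK_h$.

We use the Erd\H{o}s--Simonovits regularization lemma in the form of Jiang and Seiver \cite[Proposition 2.7]{JS}. After passing to a maximum cut, which keeps at least half of every degree, it gives the following.

\begin{lemma}\label{reg}
For $0<\gamma<1$ there are $C,\kappa,\eta>0$ such that every graph with $N$ vertices and at least $CN^{1+\gamma}$ edges, where $N$ is large, has a bipartite subgraph on $n\ge N^\eta$ vertices with minimum degree $d\ge n^\gamma$ and maximum degree at most $\kappa d$.
\end{lemma}

Accordingly, for the rest of the paper:
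\begin{quote}
$G$ is a $\tK_h$-free bipartite graph on $n$ vertices, with all degrees in $[d,\kappa d]$, where $d\ge n^{2/7+\eps}$ and $n$ is sufficiently large.
\end{quote}
It suffices to show that $G$ contains $H_\ell$, and that $G$ contains $J_\ell$ or $K^*$. All asymptotic estimates are uniform: they depend only on $\eps,\ell,\kappa$ and, where it appears, a fixed constant $c>0$.

Write $\cd(u,v)$ for the number of common neighbours of $u,v$ in $G$.

\begin{lemma}\label{codeg}
$\sum_{u\ne v}\cd(u,v)^2=O(nd^2)$.
\end{lemma}

\begin{proof}
Call a pair of distinct vertices \emph{heavy} if its codegree is at least $h^2$, and \emph{light} otherwise. No $h$ vertices are pairwise heavy, as they would extend greedily to a copy of $\tK_h$. By Tur\'an's theorem, any $s\ge2h$ vertices therefore contain at least $s^2/(2h)-s/2\ge s^2/(4h)$ light pairs.

Fix $u$, and apply this to $N(u)\cap N(v)$ for each $v$ with $\cd(u,v)\ge2h$. Each light pair in $N(u)$ is counted for fewer than $h^2$ vertices $v$. So these $v$ contribute at most $4h^3(\kappa d)^2$ to $\sum_v\cd(u,v)^2$. The other $v$ contribute at most $2h\sum_v\cd(u,v)\le2h(\kappa d)^2$. Now sum over $u$.
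\end{proof}

\section{The linking lemma}

Two distinct vertices $u,v$ of $G$ are \emph{linked} if, for every set $\Phi$ of at most $h$ vertices, $G$ contains an $\ell$-chain from $u$ to $v$ with no internal vertex in $\Phi$.

A \emph{cherry} is a path with two edges. Let $\cP$ be a set of cherries of $G$ whose ends lie in one class $Y$. Let $\Gamma$ be the simple graph on $Y$ whose edges are the pairs of ends of these cherries. For each edge $uv$ of $\Gamma$, fix the midpoint $m(uv)$ of one cherry in $\cP$ with ends $u,v$.

The \emph{octagon graph} $\cA(\cP)$ has the two-element subsets of $Y$ as its vertices. Two disjoint pairs $P,Q$ are adjacent if all four pairs $uv$ with $u\in P$, $v\in Q$ are edges of $\Gamma$ and their four midpoints $m(uv)$ are distinct. The four cherries then form an $8$-cycle in $G$, the \emph{octagon} of the edge $PQ$.

\begin{lemma}\label{link}
Fix $c>0$ and suppose $|\cP|\ge cnd^2$. Then $\cA(\cP)$ has a nonempty bipartite subgraph $\cB$, with classes $W_1,W_2$, such that:
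\begin{itemize}
\item[(a)] $\cB$ has minimum degree $\Omega(d^8n^{-2-5\alpha})$.
\item[(b)] For every $P\in V(\cB)$ and $x\in V(G)\setminus P$, only an $o(1)$ fraction of the edges of $\cB$ at $P$ have $x$ on their octagon.
\item[(c)] If $u\in P\in W_1$, $v\in Q\in W_2$ and $u\ne v$, then $u,v$ are linked.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1: counting octagons.}
We have $|\cP|\le\sum_{uv\in E(\Gamma)}\cd(u,v)$. Cauchy--Schwarz and Lemma \ref{codeg} give $e(\Gamma)=\Omega(nd^2)$. By convexity, $\Gamma$ has $\Omega(nd^4)$ two-edge paths $uzv$. At most $n(\kappa d)^3$ of them have $m(uz)=m(zv)$. Each of the others gives a path
\[
u,\ m(uz),\ z,\ m(zv),\ v
\]
in $G$, which we call a \emph{route} for $\{u,v\}$.

Let $w(P)$ be the number of routes for $P$, and let $w(P,x)$ be the number of these having $x$ as an internal vertex. Put $\omega(P)=w(P)^2$ and $M=\sum_P\omega(P)$. We have $\sum_Pw(P)=\Theta(nd^4)$. Also $w(P)\le n$, since a route for $P$ is determined by its middle vertex. Hence, using Cauchy--Schwarz,
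\[
M=\Omega(d^8),\qquad M\le n^4,\qquad nd^4/M=O(n/d^4)=O(n^{-1/7}).
\]

We claim that
\begin{equation}\label{conflict}
\sum_P\sum_xw(P,x)^2=O(Mn^{-1/14}).
\end{equation}
The left side counts ordered pairs of routes with the same ends, together with a common internal vertex $x$. Equal routes contribute $O(nd^4)$. Distinct routes have distinct middle vertices $z,z'$. In that case $x$ is adjacent in $G$ to $z$, to $z'$ and to an end $u$, while the other end $v$ is a common $\Gamma$-neighbour of $z,z'$. Given $z,z'$, there are at most $\kappa d\cd(z,z')$ choices for $(x,u)$. There are at most $w(\{z,z'\})+\kappa d\cd(z,z')$ choices for $v$, the second term covering the case $m(zv)=m(z'v)$. By Cauchy--Schwarz and Lemma \ref{codeg}, distinct routes contribute at most
\[
\sum_{z\ne z'}\kappa d\cd(z,z')\bigl(w(\{z,z'\})+\kappa d\cd(z,z')\bigr)
=O\bigl(\sqrt{nd^4M}+nd^4\bigr).
\]
This proves \eqref{conflict}.

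The degree of $P$ in $\cA(\cP)$ is the number of unordered pairs of internally disjoint routes for $P$. It lies between $\frac12\bigl(\omega(P)-\sum_xw(P,x)^2\bigr)$ and $\omega(P)$. Thus $\cA(\cP)$ has at least $(1/4-o(1))M$ edges. Delete every $P$ for which
\[
\omega(P)<\frac{M}{100n^2}\qquad\text{or}\qquad \max_xw(P,x)>n^{-1/30}w(P).
\]
By \eqref{conflict}, the sum of $\omega(P)$ over deleted pairs is at most $M/100+O(Mn^{1/15-1/14})$. So at least $M/5$ edges remain. Take a bipartite subgraph $\cA_1$ of the remaining graph with at least $M/10$ edges. Every vertex $P$ of $\cA_1$ satisfies
\begin{equation}\label{weight}
\omega(P)=\Omega(d^8/n^2),
\end{equation}
and for every $x\notin P$,
\begin{equation}\label{spread}
\#\{\text{edges at $P$ whose octagon contains $x$}\}\le w(P,x)w(P)\le n^{-1/30}\omega(P).
\end{equation}

\medskip\noindent\textbf{Step 2: an expanding subgraph.}
For $T\subseteq V(\cA_1)$, write $e(T)$ for the number of edges of $\cA_1$ inside $T$, and $\omega(T)=\sum_{P\in T}\omega(P)$. Choose a nonempty set $U$ maximizing $e(U)/\omega(U)^{1+\alpha}$, and let $\cA=\cA_1[U]$. Then
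\[
\theta:=\frac{e(U)}{\omega(U)}\ge\frac{e(U)}{\omega(U)^{1+\alpha}}\ge\frac{M/10}{M^{1+\alpha}}\ge\frac{n^{-4\alpha}}{10}.
\]
By maximality, $e(T)/e(U)\le(\omega(T)/\omega(U))^{1+\alpha}\le\omega(T)/\omega(U)$ for all $T\subseteq U$. Taking $T=U\setminus\{P\}$ gives $\deg_\cA(P)\ge\theta\omega(P)$.

Consider the simple random walk $P_0,P_1,\dots$ on $\cA$. Its stationary distribution is $\pi(P)=\deg_\cA(P)/(2e(U))$. We have $\pi(P)\ge n^{-4}$, since $2e(U)\le M$. We also have $\pi(P)\ge\omega(P)/(2\omega(U))$, and therefore
\begin{equation}\label{expand}
\Pr\nolimits_{P_0\sim\pi}(P_0,P_1\in T)=\frac{e(T)}{e(U)}\le(2\pi(T))^{1+\alpha}.
\end{equation}
Put $\beta=10n^{4\alpha-1/30}$. Since $5\alpha<1/30$, we have $\beta=o(n^{-\alpha})$. By \eqref{spread},
\begin{equation}\label{step}
\Pr(\text{the octagon of $P_0P_1$ contains }x\mid P_0=P)\le\beta\qquad\text{for all }x\notin P.
\end{equation}

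\smallskip\noindent\emph{Claim. If $\pi(T)\le n^{-\sigma}$ and $j\ge k$, then $\Pr(P_j\in T\mid P_0=P)\le1/10$ for every $P\in U$.}
\smallskip

To prove this, put $\delta=1/(10k)$ and $T_0=T$. Let $T_{i+1}$ be the set of vertices from which one step enters $T_i$ with probability greater than $\delta$. Stationarity and \eqref{expand} give
\[
\delta\pi(T_{i+1})\le\Pr\nolimits_{P_0\sim\pi}(P_0\in T_{i+1},\,P_1\in T_i)
\le\min\bigl\{\pi(T_i),\ (2\pi(T_i\cup T_{i+1}))^{1+\alpha}\bigr\}.
\]
The first bound gives $\pi(T_{i+1})\le\pi(T_i)/\delta$, and the second then gives $\pi(T_{i+1})=O(\pi(T_i)^{1+\alpha})$. By \eqref{kchoice},
\[
\pi(T_k)=O\bigl(n^{-\sigma(1+\alpha)^k}\bigr)<n^{-4},
\]
so $T_k$ is empty. By induction on $i$, a walk starting outside $T_i$ is in $T$ after $i$ steps with probability at most $i\delta$. This proves the claim for $j=k$. For larger $j$, condition on $P_{j-k}$.

\medskip\noindent\textbf{Step 3: robust connections.}
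Call a walk in $\cA$ \emph{clean} if consecutive octagons meet only in the pair between them and nonconsecutive octagons are vertex-disjoint. Equivalently, the octagon of each step after the first meets the earlier octagons only in the pair from which that step starts.

Call $P,Q\in U$ \emph{joined} if, for every $\Phi\subseteq V(G)\setminus(P\cup Q)$ with $|\Phi|\le t$, there is a clean walk of length $2k$ from $P$ to $Q$ whose octagons avoid $\Phi$. This relation is symmetric. If $P,Q$ are not joined, fix a set $\Phi(P,Q)=\Phi(Q,P)$ witnessing this.

Let $P_0,\dots,P_{2k}$ be a random walk with $P_0\sim\pi$. By \eqref{step}, it is clean with probability $1-O(\beta)$. For its first half $\xi=(P_0,\dots,P_k)$, define
\[
T(\xi)=\{Q\in U:\ Q\text{ is not joined to }P_0,\text{ and }\Phi(P_0,Q)\text{ meets an octagon of }\xi\}.
\]
Given $P_0$, a fixed vertex $x\notin P_0$ lies on an octagon of $\xi$ with probability at most $k\beta$. Indeed, the first step whose octagon contains $x$ starts at a pair not containing $x$, so \eqref{step} applies. It follows that
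\[
\mathbb E\,\pi(T(\xi))\le tk\beta=o(n^{-\sigma}).
\]
By Markov's inequality, $\pi(T(\xi))\le n^{-\sigma}$ with probability $1-o(1)$. Conditioning on $\xi$ and applying the Claim to the remaining $k$ steps gives
\[
\Pr(P_{2k}\in T(\xi))\le1/10+o(1).
\]
The reversed walk has the same distribution, so it satisfies the same bound. If the walk is clean and its ends are not joined, then $\Phi(P_0,P_{2k})$ meets an octagon in one of its two halves. Hence $P_0,P_{2k}$ are joined with probability at least $4/5-o(1)$.

Let $R(P)$ be the set of vertices joined to $P$. By the Claim, starting vertices $P$ with $\pi(R(P))\le n^{-\sigma}$ contribute at most $1/10$ to this probability. Therefore
\begin{equation}\label{many}
\pi\{P:\pi(R(P))>n^{-\sigma}\}\ge1/2.
\end{equation}

\medskip\noindent\textbf{Step 4: choosing $\cB$.}
Choose $Z_1,\dots,Z_t$ independently according to $\pi$, and let $W=\bigcap_iR(Z_i)$. By \eqref{many} and $t\sigma=\alpha$,
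\[
\mathbb E\,\pi(W)=\sum_P\pi(P)\,\pi(R(P))^t\ge n^{-\alpha}/2.
\]
Adjacent pairs are disjoint, so stationarity and \eqref{step} give $\pi\{P:x\in P\}\le\beta$ for every $x\in V(G)$. Thus some two of the $Z_i$ intersect with probability at most $t^2\beta=o(n^{-\alpha})$. We may therefore fix pairwise disjoint $Z_1,\dots,Z_t$ with $\pi(W)\ge n^{-\alpha}/4$.

The graph $\cA$ is bipartite, and $W$ lies in the class of $Z_1$. So the number of edges meeting $W$ is
\[
2e(U)\pi(W)\ge\theta'\omega(U),\qquad\text{where }\theta'=\theta n^{-\alpha}/2\ge n^{-5\alpha}/20.
\]
Keep only these edges, and repeatedly delete any vertex $P$ whose current degree is less than $\theta'\omega(P)$. Fewer than $\theta'\omega(U)$ edges are lost in these deletions, so a nonempty graph $\cB$ remains. Its classes are $W_1=V(\cB)\cap W$ and $W_2=V(\cB)\setminus W$, and $\deg_\cB(P)\ge\theta'\omega(P)$ for each of its vertices. Now (a) follows from \eqref{weight}. By \eqref{spread}, the fraction in (b) is at most $20n^{5\alpha-1/30}=o(1)$.

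For (c), let $u\in P\in W_1$ and $v\in Q\in W_2$ be distinct, and let $|\Phi|\le h$. We maintain a set $\Psi$ of used vertices, initially $\Phi\cup P\cup Q$. Using (b), take three steps in $\cB$:
\[
P\to P',\qquad P'\to P'',\qquad Q\to Q'.
\]
Choose each step so that its octagon meets the current set $\Psi$ only in its starting pair, and then add that octagon to $\Psi$. Now $P'',Q'\in W$ and $|\Psi|\le h+22<t$. Hence some $Z_i$ is disjoint from $\Psi$.

Connect $P''$ to $Z_i$ by a clean walk of length $2k$ avoiding $\Psi\setminus P''$, and add its octagons to $\Psi$. Then $|\Psi|\le h+22+12k\le t$. So we can connect $Z_i$ to $Q'$ by a clean walk of length $2k$ avoiding $\Psi\setminus(Z_i\cup Q')$. We obtain a walk
\[
P,\ P',\ P'',\ \dots,\ Z_i,\ \dots,\ Q',\ Q
\]
of length $4k+3=\ell$. Its inner pairs and all its midpoints consist of distinct vertices outside $\Phi\cup P\cup Q$. From the first octagon keep only the two cherries ending at $u$, and from the last only the two ending at $v$. Together with the other octagons, these form an $\ell$-chain from $u$ to $v$ with no internal vertex in $\Phi$.
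\end{proof}

\section{The upper bounds}

We apply the linking lemma in two different ways.

\begin{lemma}\label{most}
All but $o(nd^2)$ cherries of $G$ have linked ends.
\end{lemma}

\begin{proof}
Fix $c>0$ and a class $Y$. Let $\cP$ be the set of cherries whose ends lie in $Y$ and are not linked. If $|\cP|\ge cnd^2$, apply Lemma \ref{link} and take an edge $PQ$ of $\cB$. Any $u\in P$ and $v\in Q$ are the ends of a cherry in $\cP$, yet they are linked by (c). This is a contradiction.
\end{proof}

\begin{lemma}\label{find}
Suppose that $G$ is $H_\ell$-free or $J_\ell$-free. Fix $c>0$, let $G'$ be a subgraph of $G$ with at least $cnd$ edges, and let $X$ be either class of $G$. Then $G'$ contains $\tK_{3,3}$ with its branch vertices in $X$.
\end{lemma}

\begin{proof}
By convexity, $G'$ has $\Omega(nd^2)$ cherries with ends in $X$. Apply Lemma \ref{link} to this set of cherries. For $i=1,2$, let $S_i\subseteq X$ be the union of the pairs in $W_i$. By (a), both $|S_i|$ tend to infinity.

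Suppose that $G$ has six vertex-disjoint cherries with all their ends in $S_1$. Then we can embed $F^{[\ell]}$ for both $F=\tK_{3,3}$ and $F=C_4$, as follows. Use $|A|$ of the cherries as the paths $a_x\,x\,a'_x$, and place $B$ on distinct unused vertices of $S_2$. By (c), we can add the required chains one at a time, each internally avoiding the fewer than $h$ vertices already used. This contradicts the hypothesis. The same argument applies with $S_1,S_2$ exchanged. Taking maximal families of disjoint cherries, we obtain a set $\Phi$ of at most $30$ vertices such that
\begin{equation}\label{hit}
\text{$\Phi$ meets every cherry with both ends in $S_1$ or both ends in $S_2$.}
\end{equation}

Let $\cB'$ consist of the vertices of $\cB$ disjoint from $\Phi$ and the edges of $\cB$ whose octagons avoid $\Phi$. By (b), every vertex of $\cB$ has a neighbour disjoint from $\Phi$, so $\cB'$ is nonempty. By (a) and (b), its minimum degree $D$ is $\Omega(d^8n^{-2-5\alpha})$. Thus
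\begin{equation}\label{large}
D/d=\Omega(n^{7\eps-5\alpha})\longrightarrow\infty.
\end{equation}

Let $\Lambda$ be the graph on $X$ formed by all pairs $uv$ with $u\in P$, $v\in Q$ and $PQ\in E(\cB')$. Every edge of $\Lambda$ can be written as $s_1s_2$ with $s_i\in S_i$. If two distinct edges $s_1s_2$ and $s'_1s'_2$ had the same midpoint $y$, then $s_i\ne s'_i$ for some $i$, and the cherry $s_i\,y\,s'_i$ would contradict \eqref{hit}. So the edges of $\Lambda$ have distinct midpoints. Consequently $\Lambda$ has maximum degree at most $\kappa d$, and it suffices to find $K_{3,3}$ in $\Lambda$.

Suppose that $\Lambda$ is $K_{3,3}$-free. For $P\in V(\cB')$, let $N_\Lambda(P)$ be the common neighbourhood in $\Lambda$ of the two vertices of $P$. Choose $P$ minimizing $r=|N_\Lambda(P)|$. Its at least $D$ neighbours $Q$ in $\cB'$ are distinct two-element subsets of $N_\Lambda(P)$. In particular, $r\ge4$.

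For these $Q$, the sets $N_\Lambda(Q)\setminus P$ have size at least $r-2$, by minimality. They are pairwise disjoint: a vertex in two of them would have three neighbours in $N_\Lambda(P)$, and together with $P$ it would give a $K_{3,3}$. Every vertex in these sets has a neighbour in $N_\Lambda(P)$. Therefore
\[
D(r-2)\le r\kappa d.
\]
This gives $D\le2\kappa d$, contradicting \eqref{large}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Let $G$ be as in Section \ref{setting}, with classes $X,Y$, and suppose that it is $H_\ell$-free. Call an edge $xb$, with $x\in X$ and $b\in Y$, \emph{bad} if more than $d/10$ vertices of $N(x)\setminus\{b\}$ fail to be linked to $b$. A bad edge lies in more than $d/10$ cherries whose ends are not linked. By Lemma \ref{most}, there are $o(nd)$ bad edges.

At least $nd/3$ edges are therefore not bad. By Lemma \ref{find}, they contain a copy of $\tK_{3,3}$ with branch set $A\subseteq X$ and subdivision set $B\subseteq Y$. For each $x\in A$, at least $7d/10-3$ vertices of $N(x)$ are linked to all three neighbours of $x$ in this copy. Choose two of them as $a_x,a'_x$, so that the twelve chosen vertices are distinct and lie outside $B$.

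For every edge $xb$ of the copy, both $a_x$ and $a'_x$ are linked to $b$. Add the $36$ required chains one at a time, each internally avoiding the fewer than $h$ vertices already used. This gives a copy of $H_\ell$, a contradiction. Lemma \ref{reg}, with $\gamma=2/7+\eps$, now gives $\ex(N,H_\ell)=O(N^{9/7+\eps})$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{two}]
Let $G$ be as in Section \ref{setting}, with classes $X,Y$, and suppose that it is $J_\ell$-free. We find $K^*$ by the gluing argument of \cite{DGL}. Note that $|Y|\ge e(G)/(\kappa d)\ge n/(2\kappa)$. By Chernoff's bound, there is a partition $X=X_1\cup X_2$ such that every vertex of $Y$ has at least $d/3$ neighbours in each part.

Take a maximal family of copies of $\tK_{3,3}$ in $G[X_1,Y]$ that have their branch vertices in $X_1$ and are pairwise disjoint in $Y$. They cover at least half of $Y$, since otherwise Lemma \ref{find} would give another copy between $X_1$ and the uncovered vertices. Choose one vertex of $Y$ from each copy, obtaining a set $Y'$ with $|Y'|\ge|Y|/18$.

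The graph $G[X_2,Y']$ has $\Omega(nd)$ edges. By Lemma \ref{find}, it contains a copy of $\tK_{3,3}$ with its branch vertices in $Y'$. Let $y$ be one of these branch vertices. The member of our family containing $y$ has $y$ as a subdivision vertex, and it meets the new copy only in $y$. Their union is $K^*$. Lemma \ref{reg} completes the proof.
\end{proof}

\end{document}
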